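\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial Gaps and the Morse Lemma]{Polynomial Gaps and the Morse Lemma in Higher Rank Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
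Anosov subgroups are characterized by exponential growth of a ratio of singular values. We prove that growth faster than the square of the word length is already enough, and that the exponent $2$ is optimal. For groups with reductive Zariski closure the same holds for ratios of eigenvalues, with no hyperbolicity or discreteness assumption. We also show that a finitely generated group is Anosov if its simple root critical exponent is less than $1/2$. These results come from one estimate, which also gives a higher rank Morse lemma with an explicit error term.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a semisimple Lie group with symmetric space $X$ and Cartan projection $\kappa$, and let $\theta$ be a non-empty set of simple roots. In higher rank, a quasi-geodesic of $X$ can wander inside a flat. Kapovich--Leeb--Porti \cite{KLP} showed that it stays near a Weyl cone if it satisfies the following condition.

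\begin{defn}\label{URU}
A sequence $(g_n)$ in $G$ with bounded steps $g_n^{-1}g_{n+1}$ is \emph{undistorted and $\theta$-uniformly regular} if there are $a,b>0$ such that
$$\alpha(\kappa(g_p^{-1}g_q))\geq a(q-p)-b\qquad\text{for all $p\leq q$ and $\alpha\in\theta$.}$$
\end{defn}

By \cite{KLP} and Bochi--Potrie--Sambarino \cite{BPS}, a finitely generated subgroup is $P_\theta$-Anosov exactly when its word geodesics satisfy this inequality with uniform constants. For $G=SL(d,\R)$, the quantities $e^{\alpha(\kappa(g))}$ are the ratios $\sigma_k/\sigma_{k+1}$ of consecutive singular values, so the condition asks these ratios to grow exponentially.

Wen \cite{Wen} showed that in a transverse group which is not Anosov, the endpoints of such rays are negligible for Patterson--Sullivan measures. This led to the sublinearly Morse sequences of \cite{Wen}, in which the error $b$ may grow sublinearly while the linear rate is kept. In this paper we determine how much of the linear rate is needed. Our main theorem says that a logarithmic rate suffices, and gives the exact coefficient. Write $|\gamma|$ for word length.

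\begin{thm*}[Theorem \ref{main}]
A finitely generated subgroup $\Gamma\subset G$ is $P_\theta$-Anosov if and only if, for every $\alpha\in\theta$,
$$\frac{e^{\alpha(\kappa(\gamma))}}{|\gamma|^2}\longrightarrow\infty\qquad\text{as }|\gamma|\to\infty .$$
\end{thm*}

For example, a finitely generated subgroup of $SL(d,\R)$ satisfying $\frac{\sigma_k}{\sigma_{k+1}}(\gamma)\geq c|\gamma|^{2.01}$ is word hyperbolic, and the ratio in fact grows exponentially. The exponent cannot be improved: there are groups with ratio at least $c|\gamma|^2$ which are not Anosov, and not even hyperbolic (Remark \ref{sharp}). The theorem is really a statement about products of matrices, and it also sharpens the Bochi--Gourmelon criterion \cite{BG} for dominated splittings.

We know of no earlier subexponential condition on these ratios that by itself implies the Anosov property. The closest result is due to Gu\'eritaud--Guichard--Kassel--Wienhard \cite[Theorem 1.1]{GGKW}. For word hyperbolic groups they obtain continuous boundary maps from a ratio of at least $c|\gamma|^{1+\eps}$, but they use linear growth of $\alpha\circ\kappa$ along rays to obtain transversality. In negative curvature, our theorem corresponds to the fact that subexponentially distorted subgroups are quasi-convex; see \cite{IKap}.

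Bochi--Potrie--Sambarino \cite{BPS} asked whether eigenvalues can replace singular values in the characterization of Anosov representations. Kassel--Potrie \cite{KP} proved this for word hyperbolic groups. Tsouvkas \cite{Tso} extended it to a class containing the groups with non-trivial Floyd boundary, by assuming a weak form of the property U of \cite{DGLM}. We make no assumption on the abstract group, and again a polynomial gap is enough. Let $\lambda$ be the Jordan projection and $|\gamma|_\infty=\lim|\gamma^n|/n$.

\begin{thm*}[Theorem \ref{eigen}]
A finitely generated subgroup $\Gamma\subset G$ with reductive Zariski closure is $P_\theta$-Anosov if and only if, for every $\alpha\in\theta$,
$$\frac{e^{\alpha(\lambda(\gamma))}}{|\gamma|_\infty^2}\longrightarrow\infty\qquad\text{as }|\gamma|_\infty\to\infty .$$
\end{thm*}

The hypothesis on the Zariski closure cannot be dropped (Remark \ref{sol}). We do not know whether the exponent $2$ is optimal in this version.

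The third criterion does not mention word length. Let $\delta_\alpha(\Gamma)$ be the critical exponent of the Poincar\'e series $\sum_{\gamma\in\Gamma}e^{-s\alpha(\kappa(\gamma))}$.

\begin{thm*}[Theorem \ref{small}, Corollary \ref{relative}]
Let $\Gamma\subset G$ be finitely generated. If $\delta_\alpha(\Gamma)<1/2$, then $\Gamma$ is $P_{\{\alpha\}}$-Anosov. If $\delta_\alpha(\Gamma)<1$, then $\Gamma$ is virtually free; if in addition $\Gamma$ is non-elementary and $P_\theta$-transverse with $\alpha\in\theta$, then it is relatively $P_\theta$-Anosov.
\end{thm*}

The constant $1/2$ is optimal, and so is the constant $1$ for virtual freeness. For Kleinian groups, questions of this kind were studied by Kapovich \cite{MKap} and by Liu--Wang \cite{LW}, who proved convex cocompactness when the critical exponent is sufficiently small.

Finally, in Section \ref{geom} we bound the distance from an arbitrary ray with summable inverse ratios to its Weyl cone (Theorem \ref{morse}). The bound contains the Morse lemma of \cite{KLP} for rays. It also contains the sublinearly Morse lemma of \cite{Wen}, with the unspecified sublinear function there replaced by a multiple of the given error.

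All the proofs rest on one observation. The mixed second difference of $\log\|g_p^{-1}g_q\|$ in $p$ and $q$ is bounded by a constant times $\frac{\sigma_2}{\sigma_1}(g_p^{-1}g_q)$. Summing over the pairs $p\leq k\leq q$ bounds the failure of the norm to be multiplicative at $g_k$. About $n$ of these pairs have $q-p=n$, and this is the source of the exponent $2$. The rank one approximation behind this estimate is the one used in the appendix of \cite{BPS} and in the avalanche principle of Goldstein--Schlag \cite{GS}. The avalanche principle assumes a lower bound for $\|AB\|/(\|A\|\|B\|)$, whereas here such a bound is deduced from the gaps.

\section{Settings and Preliminaries}

\subsection{Singular values}
For $A\in GL(d,\R)$ with $d\geq2$, let $\sigma_1\geq\dots\geq\sigma_d$ be the singular values and $\lambda_1\geq\dots\geq\lambda_d$ the moduli of the eigenvalues. Put
$$\tau(A)=\frac{\sigma_1(A)}{\sigma_2(A)}=\frac{\|A\|^2}{\|\wedge^2A\|},\qquad \cond(A)=\|A\|\,\|A^{-1}\|.$$
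The matrix $A$ is \emph{proximal} if $\lambda_1>\lambda_2$. A singular value decomposition gives a unit vector $v$ and a unit covector $\psi$ with
\begin{equation}\label{rankone}
\frac{A}{\|A\|}=v\otimes\psi+E,\qquad\|E\|=\frac1{\tau(A)}.
\end{equation}
We fix one for each $A$, and write $U(A)$ and $U^*(A)$ for the lines spanned by $v$ and $\psi$. They are canonical when $\tau(A)>1$, and in that case $U(A^{-1})\subset\ker U^*(A)$. The distance between two lines is the sine of their angle.

\begin{lemma}[{cf.\ \cite[Lemma A.4]{BPS}}]\label{cauchy}
If $\cond(Q)\leq M$, then $d(U(A),U(AQ))$ and $d(U^*(A),U^*(QA))$ are at most $M/\tau(A)$.
\end{lemma}
\begin{proof}
Normalize $\|A\|=1$. Choose a unit vector $x$ such that $AQx$ spans $U(AQ)$ and has norm $\|AQ\|\geq1/\|Q^{-1}\|$. By \eqref{rankone}, $AQx$ is within $\|Q\|/\tau(A)$ of the line $U(A)$. For the second bound, transpose.
\end{proof}

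\subsection{Lie group theory}
Throughout, $G\subset SL(m,\R)$ is the identity component of a real semisimple algebraic group of non-compact type. Fix a maximal compact subgroup $K$, a Cartan subspace $\fa$, a closed chamber $\fa^+$ and simple roots $\Delta$. Let $o$ be the base point of $X=G/K$, and let $\kappa,\lambda:G\to\fa^+$ be the Cartan and Jordan projections.

For non-empty $\theta\subset\Delta$, let $P_\theta=L_\theta N_\theta$ be the standard parabolic subgroup whose Levi factor has simple roots $\Delta\setminus\theta$. Put $K_\theta=K\cap L_\theta$ and $\cF_\theta=G/P_\theta$. If $g=ke^{\kappa(g)}k'$ with $k,k'\in K$, put $U_\theta(g)=kP_\theta$.

\begin{fact}[{Tits \cite{Tits}; see \cite[Section 3]{GGKW}}]\label{tits}
For each $\alpha\in\Delta$ there is an irreducible representation $\Phi_\alpha$ of $G$ on a Euclidean space, carrying the Cartan involution to the inverse transpose, with the following properties. The highest restricted weight $\chi_\alpha$ has a one-dimensional weight space, spanned by a unit vector $v_\alpha$, and the stabilizer of this line is $P_{\{\alpha\}}$. The form $\chi_\alpha-\alpha$ is a weight, and for all $g\in G$,
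$$\|\Phi_\alpha(g)\|=e^{\chi_\alpha(\kappa(g))},\qquad\tau(\Phi_\alpha(g))=e^{\alpha(\kappa(g))},\qquad\frac{\lambda_1}{\lambda_2}(\Phi_\alpha(g))=e^{\alpha(\lambda(g))}.$$
\end{fact}

For $\xi=gP_\theta$ and $\alpha\in\theta$, let $\xi^\alpha$ be the line $\Phi_\alpha(g)\R v_\alpha$. The map $\xi\mapsto(\xi^\alpha)_{\alpha\in\theta}$ is an embedding, and $U_\theta(g)^\alpha=U(\Phi_\alpha(g))$ when $\alpha(\kappa(g))>0$. Whenever a root $\alpha$ is fixed, we omit $\Phi_\alpha$ and write $\|g\|$, $\tau(g)$, and so on.

\subsection{Anosov subgroups}
Word lengths are taken with respect to a finite symmetric generating set $S$. The following theorem may serve as the definition of an Anosov subgroup.

\begin{fact}[\cite{KLP,BPS}]\label{anosov}
A finitely generated subgroup $\Gamma\subset G$ is word hyperbolic and $P_\theta$-Anosov if and only if there are $a,b>0$ with $\alpha(\kappa(\gamma))\geq a|\gamma|-b$ for all $\gamma\in\Gamma$ and $\alpha\in\theta$.
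\end{fact}

Applying this to $\gamma^n$ gives $\alpha(\lambda(\gamma))\geq a|\gamma|_\infty$. In particular $\alpha(\lambda(\gamma))>0$ when $\gamma$ has infinite order, since cyclic subgroups of hyperbolic groups are undistorted.

\section{The Defect of a Product}

\begin{defn}
The \emph{defect} of $A,B\in GL(d,\R)$ is $D(A,B)=\log\dfrac{\|A\|\,\|B\|}{\|AB\|}$.
\end{defn}

We have $0\leq D(A,B)\leq\min\{\log\cond A,\log\cond B\}$. Since $\|\wedge^2(AB)\|\leq\|\wedge^2A\|\,\|\wedge^2B\|$, we also have
\begin{equation}\label{super}
\tau(AB)\geq\tau(A)\,\tau(B)\,e^{-2D(A,B)}.
\end{equation}
So a bound on defects makes gaps accumulate. We now show that gaps bound defects.

\begin{lemma}\label{mixed}
If $\cond(P)\leq M$ and $\cond(Q)\leq M$, then for every $A\in GL(d,\R)$,
$$\left|\log\frac{\|PAQ\|\,\|A\|}{\|PA\|\,\|AQ\|}\right|\leq\frac{6M^3}{\tau(A)}.$$
\end{lemma}
\begin{proof}
Normalize $\|A\|=1$, put $\eps=1/\tau(A)$, and write $A=R+E$ with $R=v\otimes\psi$ as in \eqref{rankone}. Since $R$ has rank one,
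$$\|PRQ\|=\|Pv\|\,\|\psi Q\|=\|PR\|\,\|RQ\|.$$
Moreover $\|Pv\|\geq\|P\|/M$ and $\|\psi Q\|\geq\|Q\|/M$. Hence each of the three ratios $\|PAQ\|/\|PRQ\|$, $\|PA\|/\|PR\|$ and $\|AQ\|/\|RQ\|$ is within $M^2\eps$ of $1$. If $M^2\eps\leq1/2$, the logarithm of each has absolute value at most $2M^2\eps$, and the lemma follows.

Suppose $M^2\eps>1/2$. Both $\|PAQ\|/\|AQ\|$ and $\|PA\|/\|A\|$ lie between $1/\|P^{-1}\|$ and $\|P\|$. So the left side is at most $\log M\leq2M^3\eps$.
\end{proof}

An \emph{$M$-path} is a sequence $(g_n)$ in $GL(d,\R)$, indexed by an interval of $\Z$, such that $\cond(g_n^{-1}g_{n+1})\leq M$ for all $n$. We write $g_{pq}=g_p^{-1}g_q$.

\begin{prop}\label{defect}
For every $M$-path and all indices $i\leq k\leq l\leq j$,
$$D(g_{ik},g_{kj})\leq(l-k)\log M+6M^3\sum_{i<p\leq k}\ \sum_{l\leq q<j}\frac1{\tau(g_{pq})}.$$
\end{prop}
\begin{proof}
Put $u(p,q)=\log\|g_{pq}\|$. Lemma \ref{mixed} with $A=g_{pq}$ gives
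$$|u(p-1,q+1)-u(p-1,q)-u(p,q+1)+u(p,q)|\leq\frac{6M^3}{\tau(g_{pq})}.$$
Sum the expression inside the absolute value over $i<p\leq k$ and $l\leq q<j$. The sum telescopes to
$$u(i,j)-u(i,l)-u(k,j)+u(k,l)=D(g_{ik},g_{kl})-D(g_{ik},g_{kj}).$$
It remains to note that $D(g_{ik},g_{kl})\leq\log\cond(g_{kl})\leq(l-k)\log M$.
\end{proof}

\section{Main Theorem}

For $M\geq1$ and an integer $n_0\geq1$, put $N(M,n_0)=\lceil10\exp(12M^3n_0^2)\rceil$.

\begin{thm}[Main Theorem]\label{main}
Let $\Gamma\subset G$ be generated by a finite symmetric set $S$, and put $M_\alpha=\max_{s\in S}\cond\Phi_\alpha(s)$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is word hyperbolic and $P_\theta$-Anosov.
\item For every $\alpha\in\theta$, we have $e^{\alpha(\kappa(\gamma))}/|\gamma|^2\to\infty$ as $|\gamma|\to\infty$.
\item For every $\alpha\in\theta$ there is $n_0\geq1$ such that $e^{\alpha(\kappa(\gamma))}\geq48M_\alpha^3|\gamma|^2$ whenever $n_0\leq|\gamma|\leq N(M_\alpha,n_0)$.
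\end{enumerate}
\end{thm}

Condition (3) involves only finitely many elements of $\Gamma$. We deduce the theorem from a statement about a single path.

\begin{thm}\label{paths}
Let $(g_n)$ be an $M$-path, let $n_0\geq1$, and put $N=N(M,n_0)$. Suppose that $\tau(g_{pq})\geq48M^3(q-p)^2$ whenever $n_0\leq q-p\leq N$. Then
\begin{equation}\label{goal}
\tau(g_{ij})\geq24M^3\,n^2\,2^{n/N}\qquad\text{whenever }n=j-i\geq n_0.
\end{equation}
\end{thm}
\begin{proof}
We use strong induction on $n$. For $n\leq N$, \eqref{goal} follows from the hypothesis. Let $n>N$ and $k=\lfloor(i+j)/2\rfloor$. Both $k-i$ and $j-k$ are less than $n$ and at least $n/3$, and $n/3\geq n_0$.

Apply Proposition \ref{defect} with $l=k$. Every pair in the sum has $q-p<n$, and at most $r+1$ pairs have $q-p=r$. Use $\tau\geq1$ for $r<n_0$ and the induction hypothesis for $r\geq n_0$. This gives
$$D(g_{ik},g_{kj})\leq6M^3n_0^2+\sum_{r=n_0}^{n-1}\frac{6M^3\cdot2r}{24M^3r^2}\leq6M^3n_0^2+\frac{1+\log n}2 .$$
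By the choice of $N$, we get $e^{2D(g_{ik},g_{kj})}\leq e\,nN/10\leq e\,n^2/10$. Now \eqref{super} and the induction hypothesis for the two halves give
$$\tau(g_{ij})\geq(24M^3)^2\Big(\frac n3\Big)^4\,2^{n/N}\cdot\frac{10}{e\,n^2}=24M^3n^2\,2^{n/N}\cdot\frac{240M^3}{81e}.$$
Since $240>81e$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fact \ref{anosov} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is immediate. Assume (3), and fix $\alpha\in\theta$. The image under $\Phi_\alpha$ of a word geodesic from the identity to $\gamma$ is an $M_\alpha$-path satisfying the hypothesis of Theorem \ref{paths}. Hence $\alpha(\kappa(\gamma))\geq|\gamma|\log2/N(M_\alpha,n_0)$ when $|\gamma|\geq n_0$, and Fact \ref{anosov} gives (1).
\end{proof}

\begin{rmk}[Sharpness]\label{sharp}
Let $\iota:SL(2,\R)\to SL(d,\R)$ be the irreducible representation. Then $e^{\alpha(\kappa(\iota(g)))}=\|g\|^2$ for every simple root $\alpha$. The Euclidean algorithm gives $|\gamma|\leq C\|\gamma\|$ on $SL(2,\Z)$. So $\iota(SL(2,\Z))$ satisfies $e^{\alpha(\kappa(\gamma))}\geq c|\gamma|^2$ for every $\alpha$. It contains unipotent elements of infinite order, so it is not $P_\theta$-Anosov for any $\theta$.

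A rank two parabolic subgroup of $SO_0(3,1)$ satisfies the same inequality and is not hyperbolic. Floyd \cite{Floyd} proved the inequality for geometrically finite Kleinian groups in general.
\end{rmk}

\begin{rmk}[Cocycles]
Let $A$ be a continuous invertible linear cocycle over a homeomorphism of a compact space. Apply Theorem \ref{paths} to the transposes of $\wedge^kA$ along orbits, and then apply \cite[Theorem A]{BG}. It follows that $A$ has a dominated splitting with $k$-dimensional dominating bundle if and only if $n^{-2}\frac{\sigma_k}{\sigma_{k+1}}(A^n(x))\to\infty$ uniformly in $x$.
\end{rmk}

\section{Eigenvalue Gaps}

\begin{thm}\label{eigen}
Let $\Gamma\subset G$ be a finitely generated subgroup with reductive Zariski closure. Then $\Gamma$ is word hyperbolic and $P_\theta$-Anosov if and only if, for every $\alpha\in\theta$,
\begin{equation}\label{eig}
\frac{e^{\alpha(\lambda(\gamma))}}{|\gamma|_\infty^2}\longrightarrow\infty\qquad\text{as }|\gamma|_\infty\to\infty .
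\end{equation}
\end{thm}

The forward implication was noted after Fact \ref{anosov}. For the converse, fix $\alpha\in\theta$, work in $\Phi_\alpha$, and put $M=M_\alpha$. We use two known results.

\begin{fact}[{\cite{AMS,Ben}; see \cite[Theorem 4.12]{GGKW}}]\label{ams}
If $\Gamma\subset G$ has reductive Zariski closure, there are a finite set $F\subset\Gamma$ and $C>0$ such that for every $\gamma\in\Gamma$, some $f\in F$ satisfies $\|\lambda(\gamma f)-\kappa(\gamma)\|\leq C$.
\end{fact}

\begin{fact}[{\cite[Section 2]{GHW}}]\label{ghw}
Let $R$ be a finitely generated subring of a field. There are absolute values $|\cdot|_1,|\cdot|_2,\dots$ on its fraction field such that, for any positive numbers $c_1,c_2,\dots$, only finitely many $x\in R$ satisfy $|x|_n\leq c_n$ for all $n$.
\end{fact}

\begin{lemma}\label{discrete}
If $\Gamma$ has reductive Zariski closure and satisfies \eqref{eig}, then $\Gamma$ is discrete.
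\end{lemma}
\begin{proof}
View $\Gamma$ in $SL(m,\R)$. The algebra spanned by $\Gamma$ is semisimple, so its trace form is non-degenerate. Hence there are $f_1,\dots,f_r\in\Gamma$ such that an element $\gamma\in\Gamma$ is determined by the numbers $\tr(\gamma f_i)$.

Let $\gamma$ range over the elements of $\Gamma$ in a compact subset of $G$. The elements $\gamma f_i$ have bounded Jordan projections, so \eqref{eig} gives a bound $|\gamma f_i|_\infty\leq\ell$. Apply Fact \ref{ghw} to the ring generated by the entries of the matrices in $S$. Let $b_n\geq1$ bound the operator norms of these matrices with respect to $|\cdot|_n$. Considering high powers shows that the eigenvalues of $\gamma f_i$ have absolute value at most $b_n^\ell$, for any extension of $|\cdot|_n$. Thus $|\tr(\gamma f_i)|_n\leq m\,b_n^\ell$ for all $n$. So there are finitely many possible traces, and finitely many $\gamma$.
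\end{proof}

The main difficulty is that in a general group, word length is not controlled by stable length. The next proposition is a substitute, valid for every finitely generated linear group.

\begin{prop}\label{crossing}
For every $c\geq1$ there are $T,C>0$ with the following property. Let $h\in\Gamma$ satisfy $\lambda_1(h)\geq\|h\|/c$ and $\tau(h)\geq T$, and put $\ell=2|h|_\infty+1$. Then $h=ywz^{-1}$ for some $y,w,z\in\Gamma$ with
$$|w|\leq\ell,\qquad\tau(y)\leq C\ell,\qquad\tau(z)\leq C\ell.$$
\end{prop}
\begin{proof}
Put $B=c+2$ and $L=2+\log M+\log B$. Consider a sequence of matrices of norm one, with $\lambda_1\geq1/c$ and $\tau\to\infty$. Any limit is a non-zero multiple of a rank one projection of norm at most $c$. By continuity of spectral projections, we can therefore choose $T$ so that the following holds. The matrix $h$ is proximal, and its top spectral projection $\Pi^+$ and the complementary projection $\Pi^-$ satisfy
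$$1\leq\|\Pi^\pm\|\leq B,\qquad\|h\Pi^-\|\leq e^{-L}\lambda_1(h).$$
For $x\in\Gamma$, define $\phi(x)=\log\|\Pi^+x\|-\log\|\Pi^-x\|$. For $s\in S$ we have:
\begin{enumerate}
\item[(a)] $|\phi(e)|\leq\log B$ and $|\phi(xs)-\phi(x)|\leq\log M$;
\item[(b)] $\phi(hx)\geq\phi(x)+L$;
\item[(c)] if $|\phi(x)|\leq1+\log M$, then $|\phi(xs)-\phi(x)|\leq C/\tau(x)$, where $C=C(c,M)$.
\end{enumerate}
Items (a) and (b) follow from the definitions. For (c), scale $x$ to have norm one, and write $x=v\otimes\psi+E$ as in \eqref{rankone}. Since $\|\Pi^+x\|+\|\Pi^-x\|\geq1$, both terms are at least $1/(1+eM)$. Also $\|\psi s\|\geq\|s\|/M$. As in Lemma \ref{mixed}, it follows that for large $\tau(x)$ and either sign,
$$\log\|\Pi^\pm xs\|-\log\|\Pi^\pm x\|=\log\|\psi s\|+O(1/\tau(x)).$$
Subtracting gives (c). For bounded $\tau(x)$, (c) follows from (a).

Let $x_0=e,x_1,\dots$ be a word geodesic from $e$ to $h^n$, and put $\phi_j(t)=\phi(h^{-j}x_t)$. By (b), $\phi_{j-1}\geq\phi_j+L$. Hence for $1\leq j\leq n-1$, the function $\phi_j$ starts below $-1$ and ends above $1$. Let $t_j$ be the first time at which $\phi_j\geq1$, and let $r_j$ be the last earlier time at which $\phi_j\leq0$.

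For $r_j\leq t<t_j$ we have $-\log M\leq\phi_j(t)<1$, so (c) applies. As $\phi_j$ increases by at least $1$ between $r_j$ and $t_j$, some $k_j\in[r_j,t_j)$ satisfies
$$\tau(h^{-j}x_{k_j})\leq C(t_j-r_j).$$
For $j\geq2$ we also have $\phi_{j-1}(r_j)\geq L-\log M\geq1$, so $t_{j-1}\leq r_j$.

Thus the $t_j$ increase, and they are at most $|h^n|$. Some $j$ with $2\leq j\leq n-2$ therefore satisfies $t_{j+1}-t_{j-1}\leq2|h^n|/(n-3)$. This is at most $\ell$ when $n$ is large. Take
$$y=h^{-j}x_{k_j},\qquad w=x_{k_j}^{-1}x_{k_{j+1}},\qquad z=h^{-j-1}x_{k_{j+1}}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Assume \eqref{eig}. To each $\gamma$, associate $h=\gamma f$ as in Fact \ref{ams}. Since $\kappa(h)-\kappa(\gamma)$ is bounded, there is a constant $c\geq1$ with
$$\lambda_1(h)\geq\|h\|/c,\qquad\tau(\gamma)\leq c\,\tau(h),\qquad\frac{\lambda_1}{\lambda_2}(h)\leq c\,\tau(\gamma).$$
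For $t\geq1$, put
$$W(t)=\sup\{|\gamma|:\tau(\gamma)\leq t\},\qquad\ell(t)=\sup\Big\{|g|_\infty:g\in\Gamma,\ \frac{\lambda_1}{\lambda_2}(g)\leq ct\Big\}.$$
By \eqref{eig}, $\ell(t)$ is finite and $\ell(t)=o(\sqrt t)$.

Suppose $\tau(\gamma)\leq t$. Then $|h|_\infty\leq\ell(t)$. Since $\|\lambda(h)\|\leq|h|_\infty\max_{s\in S}\|\kappa(s)\|$, this bounds $\kappa(\gamma)$ in terms of $t$. So $W(t)$ is finite by Lemma \ref{discrete}.

Let $T$ and $C$ be given by Proposition \ref{crossing}. If $\tau(h)<T$, then $|\gamma|\leq W(cT)$. Otherwise the proposition gives
$$|\gamma|\leq\max_{f\in F}|f|+2\ell(t)+1+2W\big(C(2\ell(t)+1)\big).$$
For large $t$ we conclude that $W(t)\leq o(\sqrt t)+2W(\sqrt t)$. In terms of $\omega(t)=W(t)/\sqrt t$, this reads
$$\omega(t)\leq o(1)+2t^{-1/4}\,\omega(\sqrt t).$$
The function $\omega$ is bounded on bounded intervals. The inequality shows first that it is bounded, and then that it tends to $0$.

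Since $|\gamma|\leq W(\tau(\gamma))$, it follows that $\tau(\gamma)/|\gamma|^2\to\infty$ as $|\gamma|\to\infty$. This holds for each $\alpha\in\theta$, so Theorem \ref{main} applies.
\end{proof}

\begin{rmk}\label{sol}
Let $\rho$ be any representation of a finitely generated group into $G$, and suppose that $\lambda(\rho(\gamma))$ satisfies \eqref{eig}. Semisimplification preserves Jordan projections, and stable lengths do not increase in a quotient. So the image of the semisimplification of $\rho$ is $P_\theta$-Anosov.

One cannot say the same of the image of $\rho$. Take $\Z^2\rtimes_A\Z\subset SL(3,\Z)$, with $A\in SL(2,\Z)$ hyperbolic. The element $(v,k)$ has stable length at most $C|k|$, and $\alpha(\lambda(v,k))=|k|\log\lambda_1(A)$ for both simple roots. This group satisfies \eqref{eig} but is not hyperbolic.
\end{rmk}

\section{Small Critical Exponent}

\begin{thm}\label{small}
Let $\Gamma\subset G$ be finitely generated, let $\alpha\in\Delta$, and suppose that
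\begin{equation}\label{summable}
\sum_{\gamma\in\Gamma}e^{-\alpha(\kappa(\gamma))}<\infty .
\end{equation}
\begin{enumerate}
\item $\Gamma$ is $P_{\{\alpha\}}$-Anosov if and only if $\alpha(\lambda(\gamma))>0$ for every $\gamma\in\Gamma$ of infinite order.
\item If $\sum_{\gamma\in\Gamma}e^{-\alpha(\kappa(\gamma))/2}<\infty$, then $\Gamma$ is $P_{\{\alpha\}}$-Anosov.
\item $\Gamma$ is virtually free.
\end{enumerate}
\end{thm}

With $\iota$ as in Remark \ref{sharp}, the image of a unipotent cyclic group has $\delta_\alpha=1/2$, and the image of a cocompact Fuchsian group has $\delta_\alpha=1$. So the exponents in (2) and (3) are optimal.

The idea is to apply Proposition \ref{defect} at a place where all the elements $g_{pq}$ in the sum are distinct. Such places are supplied by combinatorics on words.

\begin{fact}[{Critical factorization theorem; see \cite[Chapter 8]{Lot}}]\label{cft}
Let $x_0\cdots x_{n-1}$ be a word with $n\geq2$. For $0<k<n$, its local period at $k$ is the least $s\geq1$ such that $x_i=x_{i+s}$ whenever $k-s\leq i<k$ and both letters exist. Then the least period of the word is the maximum of its local periods.
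\end{fact}

\subsection{Words of infinite defect}
We may assume that $\Gamma$ is infinite. Work in $\Phi_\alpha$, and put $M=M_\alpha$. Order $S$. The \emph{normal form} of an element is the lexicographically first among the shortest words representing it. Subwords of normal forms are normal forms, and distinct normal forms represent distinct elements.

Let $\Sigma\subset S^\Z$ be the compact shift-invariant set of words all of whose finite subwords are normal forms. For $x\in\Sigma$, write $x_{pq}$ for the word $x_p\cdots x_{q-1}$, and also for the element it represents.

Let $w$ be a geodesic word, with prefix $w'$ and suffix $w''$ of length $n$. Lemma \ref{cauchy} gives
\begin{equation}\label{tail}
d(U(w),U(w')),\ d(U^*(w),U^*(w''))\ \leq\ M\sum_{|\gamma|\geq n}\frac1{\tau(\gamma)},
\end{equation}
and the right side tends to $0$ by \eqref{summable}. So the limits
$$v(x)=\lim_{q\to+\infty}U(x_{0q}),\qquad\psi(x)=\lim_{p\to-\infty}U^*(x_{p0})$$
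exist and are continuous on $\Sigma$. Using unit representatives, put $\beta(x)=|\psi(x)(v(x))|$.

Suppose $a_nb_n$ are normal forms with $|a_n|,|b_n|\to\infty$, which converge to $x\in\Sigma$ when the origin is placed between $a_n$ and $b_n$. By \eqref{rankone} and \eqref{tail},
\begin{equation}\label{angle}
e^{-D(a_n,b_n)}\longrightarrow\beta(x).
\end{equation}
Moving the cut by one letter changes a defect by at most $\log M$. Hence
$$\cL=\{x\in\Sigma:\beta(x)=0\}$$
is compact and shift-invariant.

\begin{prop}\label{finite}
The set $\cL$ is finite. In particular, its elements are periodic.
\end{prop}
\begin{proof}
Say that $x$ has a \emph{central square of size $s\geq1$} if $x_i=x_{i+s}$ for $-s\leq i<0$. Suppose $x\in\Sigma$ has none. Then the words $x_{pq}$ with $p\leq0\leq q$ are pairwise distinct. Indeed, an equality $x_{pq}=x_{p+s,q+s}$ with $s\geq1$ and $p+s\leq0\leq q$ would give a central square of size $s$. These words therefore represent distinct elements, and Proposition \ref{defect} gives
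$$D(x_{i0},x_{0j})\leq6M^3\sum_{\gamma\in\Gamma}\frac1{\tau(\gamma)}\qquad\text{for all }i\leq0\leq j.$$
By \eqref{angle}, $x\notin\cL$.

So every word of $\cL$ has a central square. Having a central square of a given size is an open condition. By compactness, each word of $\cL$ has one of size at most some fixed $s_0$. By shift invariance, all local periods of all finite subwords of words in $\cL$ are at most $s_0$. By Fact \ref{cft}, these subwords have period at most $s_0$. Hence so does every word of $\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
(1) The forward implication was noted after Fact \ref{anosov}. Conversely, suppose that every element of infinite order is proximal. A word of $\cL$ has the form $\cdots www\cdots$, where $w$ has infinite order. If $\Pi^+$ is the top spectral projection of $w$, then $e^{-D(w^n,w^n)}\to1/\|\Pi^+\|>0$. This contradicts \eqref{angle}, so $\cL$ is empty.

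It follows that $D(a,b)\leq C$ for all normal forms $ab$. Otherwise there would be a sequence $a_nb_n$ with $D(a_n,b_n)\to\infty$. Both lengths would tend to infinity, and by \eqref{angle} a subsequence would converge to a point of $\cL$.

Put $f(n)=\min_{|\gamma|=n}\log\tau(\gamma)\geq0$. By \eqref{super}, $f(n+n')\geq f(n)+f(n')-2C$. By \eqref{summable}, some $n_1\geq1$ satisfies $f(n_1)\geq2C+1$. Then $f(n)\geq\lfloor n/n_1\rfloor$, and Fact \ref{anosov} applies.

(2) By (1), it suffices to show that a non-proximal matrix $w$ satisfies $\tau(w^n)\leq Cn^2$. For then an element of infinite order which is not proximal would make the series diverge. Let $r$ be the largest size of a complex Jordan block of $w$ with eigenvalue of modulus $\lambda_1$. The $n$th power of this block has singular values comparable to $\lambda_1^nn^{r-1},\lambda_1^nn^{r-3},\dots$. So $\sigma_1(w^n)\leq C\lambda_1^nn^{r-1}$, and if $r\geq2$ then $\sigma_2(w^n)\geq c\lambda_1^nn^{r-3}$. If $r=1$, then $\sigma_2(w^n)\geq c\lambda_1^n$, because $w$ has a second eigenvalue of modulus $\lambda_1$.

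(3) By the theorems of Selberg, Grushko and Stallings, a finite index subgroup of $\Gamma$ is a free product of finitely many infinite cyclic groups and finitely generated one-ended groups. Subgroups inherit \eqref{summable}, so it suffices to show that $\Gamma$ cannot be one-ended.

Suppose it is, and let $B\subset\Gamma$ be finite. Any two sufficiently long elements are joined by a simple path avoiding $B$. By Lemma \ref{cauchy}, their images under $U$ are within $M\sum_{\gamma\notin B}1/\tau(\gamma)$ of each other. Hence $U(\gamma)$ converges to a single line $v_0$ as $|\gamma|\to\infty$.

For every $x\in\Sigma$ we then have $v(x)=v_0$. Letting $p\to-\infty$ in $U(x_{p0}^{-1})\subset\ker U^*(x_{p0})$ gives $v_0\subset\ker\psi(x)$. So $\Sigma=\cL$. By Proposition \ref{finite}, the words of $\Sigma$ have a common period $s$. By compactness, every normal form is $s$-periodic after deleting a bounded number of letters at each end. The spheres of $\Gamma$ thus have bounded cardinality, and $\Gamma$ is virtually cyclic \cite{WvdD}. This contradicts one-endedness.
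\end{proof}

\subsection{Relatively Anosov subgroups}
Let $\theta$ be symmetric under the opposition involution. A subgroup $\Gamma$ is \emph{$P_\theta$-transverse} if $\min_{\alpha\in\theta}\alpha(\kappa(\gamma))\to\infty$ on $\Gamma$, and distinct points of the limit set $\Lambda_\theta(\Gamma)$ are transverse. Here $\Lambda_\theta(\Gamma)$ is the set of limits of $U_\theta(\gamma_n)$ along sequences of distinct elements. Such a group is \emph{relatively $P_\theta$-Anosov} if it is relatively hyperbolic, with Bowditch boundary equivariantly homeomorphic to $\Lambda_\theta(\Gamma)$. We allow an empty peripheral structure.

\begin{cor}\label{relative}
A finitely generated non-elementary $P_\theta$-transverse group that satisfies \eqref{summable} for some $\alpha\in\theta$ is relatively $P_\theta$-Anosov, with virtually cyclic peripheral subgroups.
\end{cor}
\begin{proof}
Besides the line $\xi^\alpha$, a flag $\xi\in\cF_\theta$ determines a hyperplane $\xi_\alpha\supset\xi^\alpha$. We have $\xi^\alpha\not\subset\zeta_\alpha$ when $\xi$ and $\zeta$ are transverse, and $U_\theta(\gamma^{-1})_\alpha=\ker U^*(\gamma)$ for long $\gamma$; see \cite[Section 3]{GGKW}. In particular $\xi\mapsto\xi^\alpha$ is injective on $\Lambda_\theta(\Gamma)$.

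By Theorem \ref{small}, $\Gamma$ is hyperbolic. By \eqref{tail} and Lemma \ref{cauchy}, $U(\gamma_n)$ converges whenever $\gamma_n$ converges in the Gromov boundary $\partial\Gamma$. So $U_\theta$ extends to a continuous equivariant surjection $\pi:\partial\Gamma\to\Lambda_\theta(\Gamma)$.

Up to the action of $\Gamma$, any two distinct points of $\partial\Gamma$ are the endpoints $x^-,x^+$ of some $x\in\Sigma$. We have $v(x)=\pi(x^+)^\alpha$ and $\ker\psi(x)=\pi(x^-)_\alpha$. Hence $\pi(x^-)=\pi(x^+)$ if and only if $x\in\cL$.

By Proposition \ref{finite}, $\pi$ identifies exactly the pairs of fixed points of the conjugates of finitely many maximal virtually cyclic subgroups. The group $\Gamma$ is hyperbolic relative to representatives of these conjugacy classes \cite[Theorem 7.11]{Bow}. The Bowditch boundary is precisely this quotient of $\partial\Gamma$ \cite{Tran}.
\end{proof}

\section{A Geometric Interpretation}\label{geom}

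Geometrically, the defect controls the distance to a Weyl cone. For $\xi=kP_\theta$ with $k\in K$, the closed \emph{Weyl cone} with tip $o$ is $V(o,\xi)=kK_\theta\exp(\fa^+)o$.

\begin{lemma}\label{cone}
There is $C>0$ with the following property. Let $g\in G$, $\xi\in\cF_\theta$ and $D\geq0$. Suppose that for each $\alpha\in\theta$, a unit vector $v\in\xi^\alpha$ satisfies $\|\Phi_\alpha(g)\|\,\|\Phi_\alpha(g)^{-1}v\|\leq e^D$. Then $d_X(go,V(o,\xi))\leq C(1+D)$.
\end{lemma}
\begin{proof}
Translating by $K$, assume $\xi=P_\theta$. We may multiply $g$ on the right by $K$ and on the left by $K_\theta$. Using $G=P_\theta K$ and the Cartan decomposition of $L_\theta$, we reduce to $g=e^Hn$, where $n\in N_\theta$, $H\in\fa$, and $\alpha'(H)\geq0$ for $\alpha'\in\Delta\setminus\theta$. The hypothesis becomes
$$\|\Phi_\alpha(g)\|\leq e^{D+\chi_\alpha(H)}\qquad(\alpha\in\theta).$$
The matrix $\Phi_\alpha(g)$ is triangular, and $e^{\chi_\alpha(H)-\alpha(H)}$ is one of its eigenvalues. Hence $\alpha(H)\geq-D$ for $\alpha\in\theta$, so $H$ is within $CD$ of $\fa^+$. Since $d_X(go,e^Ho)=d_X(no,o)$, it remains to bound the latter.

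There is $Y$ in the nilradical $\mathfrak n_\theta^-$ opposite to $N_\theta$ such that $\Phi_\alpha(n)^T=\Phi_\alpha(e^Y)$ for all $\alpha$, with $\|Y\|=\|\log n\|$. From $\Phi_\alpha(g)^Tv_\alpha=e^{\chi_\alpha(H)}\Phi_\alpha(e^Y)v_\alpha$ we get $\|\Phi_\alpha(e^Y)v_\alpha\|\leq e^D$.

Grade roots and weights by the total number of roots of $\theta$ subtracted, and write $Y=\sum_{j\geq1}Y_j$. The degree $j$ part of $\Phi_\alpha(e^Y)v_\alpha$ is $Y_jv_\alpha$ plus a polynomial in $Y_1,\dots,Y_{j-1}$. The linear map $Y\mapsto(Yv_\alpha)_{\alpha\in\theta}$ is injective on $\mathfrak n_\theta^-$, because the common stabilizer of the lines $\R v_\alpha$ is $P_\theta$. By induction on $j$, we get $\|Y\|\leq Ce^{CD}$. The entries of $n^{\pm1}$ are polynomials in $\log n$, so $d_X(no,o)\leq C(1+D)$.
\end{proof}

\begin{thm}[Morse Lemma]\label{morse}
For each $R>0$ there is $C>0$ with the following property. Let $(g_n)_{n\geq0}$ be a sequence in $G$ with $g_0=e$ and $d_X(g_no,g_{n+1}o)\leq R$. Put
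$$\eps(p,q)=\max_{\alpha\in\theta}e^{-\alpha(\kappa(g_p^{-1}g_q))},$$
and suppose that $\sum_q\eps(0,q)<\infty$. Then $U_\theta(g_n)$ converges to some $\xi\in\cF_\theta$, and for all integers $k,r\geq0$,
$$d_X(g_ko,V(o,\xi))\leq C\Big(1+r+\sum_{0<p\leq k}\ \sum_{q\geq k+r}\eps(p,q)\Big).$$
\end{thm}
\begin{proof}
Fix $\alpha\in\theta$ and work in $\Phi_\alpha$. The sequence is an $M$-path for some $M=M(R)$. By Lemma \ref{cauchy}, $U(g_n)$ converges. As this holds for each $\alpha\in\theta$, the flags $U_\theta(g_n)$ converge to some $\xi$.

Let $v\in\xi^\alpha$ be a unit vector. Since $\tau(g_j)\to\infty$, \eqref{rankone} gives
$$e^{D(g_{0k},g_{kj})}=\|g_k\|\,\frac{\|g_k^{-1}g_j\|}{\|g_j\|}\longrightarrow\|g_k\|\,\|g_k^{-1}v\|\qquad\text{as }j\to\infty.$$
Bound the left side by Proposition \ref{defect} with $l=k+r$, and apply Lemma \ref{cone}.
\end{proof}

\begin{cor}\label{rates}
Let $(g_n)_{n\geq0}$ have $g_0=e$ and bounded steps. In each of the following cases $U_\theta(g_n)$ has a limit $\xi$, and $d_k=d_X(g_ko,V(o,\xi))$ satisfies the stated bound.
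\begin{enumerate}
\item If $\eps(p,p+n)=o(n^{-2})$ uniformly in $p$, then the sequence is undistorted and $\theta$-uniformly regular, and $d_k$ is bounded.
\item If $\sum_n\sup_p\eps(p,p+n)<\infty$, then $d_k=o(k)$. If $\eps(p,p+n)=O(n^{-2})$ uniformly in $p$, then $d_k=O(\log k)$.
\item Suppose $\alpha(\kappa(g_p^{-1}g_q))\geq a(q-p)-\eta(q)$ for all $p\leq q$ and $\alpha\in\theta$, where $a>0$ and $\eta\geq0$ is concave and sublinear. Then $d_k=O(1+\eta(k))$.
\end{enumerate}
\end{cor}
\begin{proof}
In case (1), Theorem \ref{paths} shows that $\eps(p,p+n)$ decays exponentially, uniformly in $p$. Then take $r=0$ in Theorem \ref{morse}. In case (2), take $r=0$ again. The double sum is at most $\sum_{j<k}\sum_{n\geq j}\sup_p\eps(p,p+n)$, which gives both bounds.

In case (3), concavity gives $\eta(q)\leq\eta(k)+\frac a2(q-k)$ for $q\geq k$, once $k$ is large. Hence $\eps(p,q)\leq e^{\eta(k)-a(q-p)/2}$ for $p\leq k\leq q$. The double sum is then $O(e^{\eta(k)-ar/2})$, and we take $r=\lceil2\eta(k)/a\rceil$.
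\end{proof}

Join the terms of a $P_\theta$-sublinearly Morse sequence by geodesic segments, and sample the resulting path at integer times. By \cite[Section 8]{Wen}, this gives a sequence as in (3). So (3) is a quantitative form of the sublinearly Morse lemma of \cite{Wen}. By (1), the Morse boundary of \cite[Section 4]{Wen} does not get larger when exponential growth of the ratios along rays is replaced by superquadratic growth.

\end{document}
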